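# Vanishing cycles and the sum formula for Gromov–Witten invariants

Claude

*Autonomous unpublished manuscript*

**Abstract**

We extend the degeneration formula for Gromov–Witten invariants to constraints that do not extend over the degeneration. For any projective semistable family, the invariants of the smooth fiber, in all genera and with arbitrary constraints, are given by an explicit sum of residues on the singular fiber. When that fiber is $X\cup_VY$, the result is the usual sum formula with the exponential of a two-point invariant of the neck inserted between the relative invariants. Hence the full Gromov–Witten theory of the smoothing is effectively determined by those of $X$, $Y$ and $V$ and the restriction maps in cohomology.

&nbsp;

Relative Gromov–Witten invariants were introduced in [LR], [IP1] and [Li1] in order to compute invariants by cutting a manifold into pieces. Suppose that a projective manifold $Z$ degenerates to a union of two manifolds $X$ and $Y$ meeting along a smooth divisor $V$. Then $Z$ is the symplectic sum of $X$ and $Y$. The sum formula of [LR], [IP2] and [Li2] expresses the count of possibly disconnected curves in $Z$ as a convolution
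$$
{\rm GT}_Z={\rm GT}^V_X*{\rm GT}^V_Y. \tag{0.1}
$$

This formula accepts only constraints that come from the cohomology of $X\cup_VY$. It excludes the classes that pass through the neck and are moved by the monodromy. That loses half of $H^1$ when an elliptic curve degenerates, and usually part of the primitive cohomology when a hypersurface does. Ionel and Parker take up such constraints at the end of Section 8 of [IP1], and obtain invariants that depend on choices of representatives. In algebraic geometry the difficulty is known as the problem of vanishing cohomology.

In this article we solve that problem for projective degenerations. Let $N$ be the logarithm of the monodromy. In the situation above there is a splitting $H^*(Z)=P_0\oplus P_1\oplus NP_1$, where the classes in $P_0$ extend over the degeneration and each class $\beta\in P_1$ has a residue $b\in H^*(V)$. For $\gamma\in P_0$ and $\beta,\beta'\in P_1$ we prove that, as generating functions,
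$$
{\rm GT}_Z(\gamma+\beta+N\beta')={\rm GT}^V_X(\gamma)*\exp\big(\pm R(b,b';\gamma)\big)*{\rm GT}^V_Y(\gamma). \tag{0.2}
$$
Here $R(b,b';\gamma)$ counts curves in the neck, modulo scaling, with one constraint $b$, one constraint $b'$ and any number of constraints $\gamma|_V$. The precise statement is Theorem 6.2. Every term on the right is an ordinary relative invariant. As a consequence, we obtain a Mayer–Vietoris theorem for the full theory, and an algorithm for complete intersections in an arbitrary projective manifold.

Formula (0.2) is a case of a formula that holds for every projective semistable degeneration (Theorem 5.1). The usual degeneration formula is a sum over rigid configurations of the marked points in the dual complex of the singular fiber. Constraints of total weight $2k$ are instead computed by a sum over $k$-dimensional families of configurations. Each family is weighted by its volume and by a determinant of residues.

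The proof has three parts. First, Hodge theory shows that the invariants are homogeneous for the monodromy weights. Thus, if we twist the $i$th constraint by $e^{c_iN}$, it suffices to find one homogeneous part of a polynomial in the $c_i$. Second, we represent the twisted constraints by explicit closed forms, obtained by adding a radial form to each angular form. Finally, we let the neck become infinitely long. The integral defining the invariant then concentrates along the strata on which the radial and angular directions balance.

Section 1 fixes notation, and Sections 2, 3 and 4 carry out these three steps. Section 5 gives the general formula and Section 6 specializes it to sums. Section 7 contains examples. Our results have three limits. Curve classes are separated only modulo torsion. When the singular fiber has triple points, the formula reduces the problem to logarithmic invariants of that fiber, which we do not compute further. And the results do not extend to arbitrary symplectic sums, as Example 7.3 shows.

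For constraints that extend, the Mayer–Vietoris theorem is due to Maulik and Pandharipande [MP], and the decomposition over rigid tropical curves to Abramovich, Chen, Gross and Siebert [ACGS]. Vanishing classes were treated for curves by Okounkov and Pandharipande [OP] and Janda [J], and for complete intersections in projective space by Argüz, Bousseau, Pandharipande and Zvonkine [ABPZ]. Those methods are recursive and use large monodromy groups. The closest general result is due to Maulik and Ranganathan [MR]. They show that the Gromov–Witten cycles of the smooth fiber, including those with vanishing constraints, lie in the span of the cycles of the strata over the tautological ring. What is new here is a formula for their values. Limit Hodge structures are also applied to the sum formula in [GWY], in the study of Virasoro operators. The operator $R$ is a term of the Hamiltonian of symplectic field theory [EGH]. Our description of the monodromy follows Clemens [C] and its tropical counterpart [MZ], and our limiting argument is of the kind used in [BJ] and [DHL].

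**Contents**

1. Semistable degenerations
2. Weights and rim tori
3. Residues and monodromy
4. Limits of integrals
5. The degeneration formula
6. The sum formula
7. Examples

## 1. Semistable degenerations

Cohomology has complex coefficients throughout, and tensor products of graded algebras carry the usual signs.

**Definition 1.1.** A *semistable family* is a proper morphism $\pi:\mathcal Z\to B$ from a smooth complex variety to a smooth algebraic curve, smooth over $B\setminus\{0\}$, whose fiber $Z_0$ is a reduced normal crossing divisor made up of smooth divisors $Z_a$. We call the $Z_a$ *components*, but allow them to be disconnected. The family is a *degeneration* if $\pi$ is projective with connected fibers.

Fix a degeneration and a local coordinate $t$ at $0$. We identify the fibers $Z_t$ for small real $t>0$ and call them $Z$. Over a small disk $\mathcal Z$ retracts to $Z_0$, so there are maps $H_2(Z;\mathbb Z)\to H_2(Z_0;\mathbb Z)$ and $H^*(Z_0)\to H^*(Z)$. For a nonempty set $I$ of components put
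$$
Z_I=\bigcap_{a\in I}Z_a,\qquad M_I=\Big(\bigoplus_{a\in I}\mathbb C\,\theta_a\Big)\Big/\Big(\sum_{a\in I}\theta_a\Big).
$$
At a general point of $Z_I$ the Milnor fiber is homotopy equivalent to a torus whose first cohomology is $M_I$.

Fix also $g$ and $n$. Let $\kappa$ be the product of a monomial in the descendant classes $\psi_i$ and a class from $H^*(\overline{\mathcal M}_{g,n})$. For $A\in H_2(Z;\mathbb Z)$, pushing forward by the evaluation map defines a class $\xi_A\in H^*(Z^n)$ with
$$
{\rm GW}_A(\gamma_1,\dots,\gamma_n):=\int_{[\overline{\mathcal M}_{g,n}(Z,A)]^{\rm vir}}\Big(\prod_i{\rm ev}_i^*\gamma_i\Big)\kappa=\int_{Z^n}(\gamma_1\times\dots\times\gamma_n)\,\xi_A. \tag{1.1}
$$

The fiber power of $\mathcal Z$ is singular, so we will use a resolution of it.

**Definition 1.2.** A *model of $Z^n$* is a semistable family $\mathcal W\to B$ with morphisms $p_1,\dots,p_n:\mathcal W\to\mathcal Z$ over $B$ that identify $\mathcal W$ with the $n$th fiber power of $\mathcal Z$ over $B\setminus\{0\}$. A *stratum of depth $k$* is a nonempty intersection $D$ of $k+1$ components of its central fiber.

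Models exist (see [H]). The fiber power is toroidal, and its polyhedral complex consists of products of simplices. An ordering of the $Z_a$ gives the staircase triangulation of these products, which is unimodular and has no new vertices. We call the resulting model *standard*.

Let $D$ be a stratum of depth $k$, and number the components that define it by $j=0,\dots,k$. Define $M_D$ as above, with generators $\vartheta_0,\dots,\vartheta_k$. The divisor $\sum_ap_i^*Z_a$ is the reduced central fiber of $\mathcal W$. Hence component $j$ occurs in exactly one $p_i^*Z_a$, with multiplicity one, and we write $a=p_i(j)$. Then $p_i$ maps $D$ into $Z_I$, where $I=\{p_i(0),\dots,p_i(k)\}$. There is an induced algebra homomorphism
$$
p_i^*:\Lambda M_I\otimes H^*(Z_I)\to\Lambda M_D\otimes H^*(D),\qquad \theta_a\mapsto\sum_{p_i(j)=a}\vartheta_j. \tag{1.2}
$$

## 2. Weights and rim tori

In this section we split $H^*(Z)$ in a way that all the invariants respect. The monodromy $T$ is unipotent. We take it to be clockwise parallel transport around $t=0$, and set $N=\log T$. We use the following facts from [S] and [PS, Ch. 11].

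1. $H^m(Z)$ carries a limit mixed Hodge structure. Its weight filtration is the monodromy filtration of $N$ centered at $m$, and $N$ has type $(-1,-1)$. This structure is compatible with tensor products and with Poincaré duality.
2. The classes fixed by a finite index subgroup of $\pi_1(B\setminus\{0\})$ form a pure sub-Hodge structure of weight $m$. This is the theorem of the fixed part, applied on a finite cover.
3. $\ker N$ is the image of $H^*(Z_0)$.

A mixed Hodge structure has a Deligne bigrading $\bigoplus I^{p,q}$, which is functorial and compatible with tensor products. Set
$$
H_w=\bigoplus_m\ \bigoplus_{p+q=m+w}I^{p,q}H^m(Z),\qquad P_w=H_w\cap\ker N^{w+1}\quad(w\ge0).
$$
We say that the elements of $H_w$ have *weight* $w$. The operator $N$ lowers weight by 2 and $N^w:H_w\to H_{-w}$ is an isomorphism. Therefore
$$
H^*(Z)=\bigoplus_{w\ge0}\ \bigoplus_{j=0}^wN^jP_w. \tag{2.1}
$$

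**Lemma 2.1.** (a) *If $\gamma_i\in H_{w_i}$, then ${\rm GW}_A(\gamma_1,\dots,\gamma_n)=0$ unless $\sum w_i=0$.*

(b) *Suppose that $A$ and $A'$ each carry some nonzero invariant and have the same image in $H_2(Z_0;\mathbb Q)$. Then $A-A'$ is torsion.*

*Proof.* Suppose that $\xi_A\ne0$. By deformation invariance, an element $h\in\pi_1(B\setminus\{0\})$ takes $\xi_A$ to $\xi_{hA}$. Only finitely many classes of a given degree are represented by curves in $Z$. Hence $A$ and $\xi_A$ are fixed by a subgroup of finite index. By fact 2, applied to $Z$ and to $Z^n$, both $\xi_A$ and the Poincaré dual of $A$ have weight zero. Poincaré duality pairs weight $w$ only with weight $-w$, which gives (a).

In (b), it follows that $A$ and $A'$ pair trivially with $H_w$ for $w\neq0$. They are killed by $N$, so they also pair trivially with the image of $N$. By (2.1) they are determined, up to torsion, by their pairings with $P_0$. These pairings agree by fact 3. ∎

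For a sum $X\cup_VY$, part (b) says that classes differing by a rim torus of infinite order cannot both contribute.

## 3. Residues and monodromy

We next represent classes on $Z$ by forms whose behavior as $t\to0$ is explicit.

Let $s_a$ be the canonical section of $\mathcal O(Z_a)$. Choose Hermitian metrics near $Z_0$ with $\prod|s_a|=|t|$, and put
$$
\ell_a=-\log|s_a|,\qquad \theta_a=\frac1{2\pi}\,{\rm Im}\,\partial\log|s_a|^2,\qquad L=-\log|t|.
$$
Then $\sum\ell_a=L$ and $\sum\theta_a=d\arg t/2\pi$. The form $\theta_a$ is smooth off $Z_a$. If $x_a$ is a local equation of $Z_a$, then $\theta_a-d\arg x_a/2\pi$ is smooth. In particular $d\theta_a$ is smooth everywhere.

Let $\Omega$ be the sheaf on $Z_0$ of germs of smooth forms on $\mathcal Z$. Adjoin to it odd symbols $\theta_a$, whose differentials are the smooth forms $d\theta_a$. Impose the relation $\sum\theta_a=0$ and, off $Z_a$, identify the symbol $\theta_a$ with the smooth form $\theta_a$. This gives a complex $\mathcal C$ of fine sheaves. Let $\mathcal C_w$ be the subcomplex of expressions involving at most $w$ symbols. Its global sections have the form
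$$
\phi=\sum_{|J|\le w}\theta_J\wedge\eta_J, \tag{3.1}
$$
where $\theta_J$ is the product of the $\theta_a$ with $a\in J$, and $\eta_J$ is smooth near $Z_0$. Such a section restricts to a form on $Z_t$ for small $t>0$.

**Lemma 3.1.** *Every class in $\ker N^{w+1}$ is represented by a closed section of $\mathcal C_w$.*

*Proof.* Consider a point lying on exactly the components in $I$, and choose coordinates there with $t=\prod_{a\in I}x_a$. Replacing the symbols by the closed forms $d\arg x_a/2\pi$ identifies the stalk of $\mathcal C$ with $\Lambda M_I\otimes\Omega$, with differential acting only on $\Omega$. By the Poincaré lemma its cohomology is $\Lambda M_I$, and this maps isomorphically to the cohomology of the Milnor fiber. Thus $\mathcal C$ is a fine model of the complex $R\Psi\mathbb C$ of nearby cycles. In the same way $\mathcal C_w$ is a fine model of the truncation $\tau_{\le w}R\Psi\mathbb C$.

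For a projective semistable family, the image of $H^*(Z_0,\tau_{\le w}R\Psi\mathbb C)$ in $H^*(Z)$ is $\ker N^{w+1}$. This is a theorem of Saito and Zucker [SZ]; see also [I, §2.4]. ∎

**Definition 3.2.** The *residue* along $Z_I$ of a closed section (3.1) of $\mathcal C_w$ is
$$
{\rm Res}_I\,\phi=\Big[\sum_{J\subset I,\ |J|=w}\theta_J\otimes\eta_J|_{Z_I}\Big]\ \in\ \Lambda^wM_I\otimes H^*(Z_I).
$$

At general points of $Z_I$ the form in brackets is the restriction of the image of $\phi$ in $\mathcal C_w/\mathcal C_{w-1}$. It is therefore closed and independent of the expression (3.1), and by continuity this holds on all of $Z_I$.

For $w=0$ the residue is simply restriction. In general it vanishes when $|I|\le w$. For $J=\{a_0<\dots<a_w\}$ it has the form
$$
{\rm Res}_J\,\phi=\theta_{a_1}\cdots\theta_{a_w}\otimes b_J,\qquad b_J\in H^*(Z_J). \tag{3.2}
$$
The classes $b_J$ determine all other residues. Indeed, setting $\theta_a=0$ for $a\in I\setminus J$ takes ${\rm Res}_I\,\phi$ to ${\rm Res}_J\,\phi|_{Z_I}$, and the resulting map $\Lambda^wM_I\to\bigoplus_J\Lambda^wM_J$ is injective.

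Now fix finitely many closed sections, with expressions (3.1). Choose a large number $R_0$ and a smooth function $f\geq0$ with $f=0$ on $(-\infty,R_0]$ and $f'=1$ on $[R_0+1,\infty)$. For small $t\neq0$ the functions
$$
\rho_a=\frac{f(\ell_a)}{\sum_bf(\ell_b)}
$$
form a partition of unity. The denominator is $L+O(1)$, so
$$
d\rho_a=\sum_bg_{ab}\,d\ell_b\qquad\text{with}\quad|g_{ab}|\le C/L. \tag{3.3}
$$
For a number $c$, let $\phi(c)$ be the form on $Z_t$ obtained from (3.1) by replacing each $\theta_a$ by $\theta_a+c\,d\rho_a$.

**Lemma 3.3.** *If $R_0$ is large and $t$ is small, then $\phi(c)$ is closed and represents $e^{cN}[\phi]$.*

*Proof.* Near each point of $Z_0$, the formal differential of (3.1) lies in the ideal generated by the relations defining $\mathcal C$ at that point. Cover $Z_0$ by finitely many such neighborhoods in $\mathcal Z$. Shrink them so that the closure of each misses every $Z_b$ whose symbol is identified there with a smooth form. For large $R_0$, the corresponding functions $\rho_b$ vanish on that neighborhood.

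Pull the family back to the real line by $c\mapsto te^{-2\pi ic}$. On the total space put
$$
\tilde\theta_a=\theta_a+d(c\rho_a).
$$
Then $d\tilde\theta_a=d\theta_a$ and $\sum\tilde\theta_a=-dc+dc=0$. Moreover $\tilde\theta_b=\theta_b$ on any open set where $\rho_b=0$. Thus the $\tilde\theta_a$ satisfy all the relations, and substituting them in (3.1) gives a closed form.

For an integer $c$, the restriction of this form to the fiber over $c$ is $\phi(c)$. Hence $\phi(c)$ is closed and $[\phi(c)]=T^c[\phi]$. Both assertions are polynomial in $c$, so they hold for all $c$. ∎

## 4. Limits of integrals

This section contains the main calculation. It applies to any cohomology class on a model $\mathcal W$ of $Z^n$.

Let $D$ be a stratum of depth $k$. Take a second copy of $M_D$, with generators $\varrho_0,\dots,\varrho_k$, and let
$$
\iota_c:\Lambda M_D\to\Lambda(M_D\oplus M_D),\qquad\vartheta_j\mapsto\vartheta_j+c\varrho_j.
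$$
For an element of $\Lambda(M_D\oplus M_D)\otimes H^*(D)$, let $\langle\,\cdot\,\rangle\in H^*(D)$ be the coefficient of $\vartheta_1\varrho_1\cdots\vartheta_k\varrho_k$. This is unchanged by an integral change of basis made in both copies.

**Definition 4.1.** Let $\phi_i$ be closed sections of $\mathcal C_{w_i}$, with $w_1+\dots+w_n=2k$. Their *residue polynomial* on $D$ is
$$
Q_D(c_1,\dots,c_n)=\Big\langle\prod_{i=1}^n\iota_{c_i}\,p_i^*\,{\rm Res}\,\phi_i\Big\rangle\ \in\ H^*(D)[c_1,\dots,c_n],
$$
where $p_i^*$ is the map (1.2) and the residue is taken along the corresponding $Z_I$.

This polynomial is homogeneous of degree $k$. It is a combination of products of the classes (3.2), and the coefficients are $2k\times2k$ determinants.

**Proposition 4.2.** *Let $\xi$ be a cohomology class on a neighborhood of the central fiber of $\mathcal W$. Then the part of degree $k$ of the polynomial*
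$$
\int_{Z^n}\big(e^{c_1N}[\phi_1]\times\dots\times e^{c_nN}[\phi_n]\big)\,\xi
$$
*is*
$$
\frac1{k!}\sum_{{\rm depth}\,D=k}\ \int_DQ_D(c)\,\xi. \tag{4.1}
$$

*Proof.* Represent $\xi$ by a smooth closed form. On the fiber $W_t=Z_t^n$, let $\Phi_t$ be the part of
$$
p_1^*\phi_1(c_1)\wedge\dots\wedge p_n^*\phi_n(c_n)\wedge\xi
$$
that has top degree as a form and degree $k$ in $c$. By Lemma 3.3, $\int\Phi_t$ is the required polynomial for every small $t>0$. We fix $c$ and compute the limit as $t\to0$.

Using a partition of unity on $\mathcal W$, we can work in a compact subset of a chart $(u_0,\dots,u_m,z)$ with $|u_j|<1$ and $t=u_0\cdots u_m$. Write
$$
u_j=\exp(-r_j+2\pi i\,\alpha_j).
$$
On $W_t$ we have $\sum r_j=L$ and $\sum d\alpha_j=0$. Let $\mu$ be Lebesgue measure on $W_t$ in the coordinates $(r,\alpha,z)$.

*Step 1: a bound on the integrand.* Each term of $\Phi_t$ is the product of a smooth form on $\mathcal W$, exactly $k$ factors $p_i^*d\rho_a$, and at most $k$ factors $p_i^*\theta_a$. Modulo smooth forms,
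$$
p_i^*\theta_a\equiv\sum_{p_i(j)=a}d\alpha_j,\qquad p_i^*d\ell_a\equiv\sum_{p_i(j)=a}dr_j. \tag{4.2}
$$
Expand $\Phi_t$ in $dr$, $d\alpha$, $dz$ and $d\bar z$. By (3.3) every coefficient is $O(L^{-k})$. Since
$$
du_j=u_j(-dr_j+2\pi i\,d\alpha_j),
$$
each $d\alpha_j$ supplied by a smooth form brings a further factor $e^{-r_j}$.

A nonzero monomial of top degree contains $m$ of the $d\alpha_j$, with distinct indices. At most $k$ of these come from the first sum in (4.2), so at least $m-k$ come from smooth forms. Thus for $m\ge k$
$$
|\Phi_t|\ \le\ CL^{-k}\sum_{|J|=k+1}\Big(\prod_{j\notin J}e^{-r_j}\Big)\mu, \tag{4.3}
$$
where $J$ runs over subsets of $\{0,\dots,m\}$. A chart with $m<k$ has $\mu$-measure $O(L^m)$, and so contributes nothing in the limit.

*Step 2: concentration.* Fix $J$ and set $x_j=r_j/L$ for $j\in J$. As radial coordinates use $k$ of these $x_j$, together with the $r_j$ for $j\notin J$. The Jacobian cancels the factor $L^{-k}$. The term of (4.3) indexed by $J$ is then bounded by a fixed integrable density, namely a constant times $\prod_{j\notin J}e^{-r_j}$, with $x$ ranging in the unit simplex. For $\delta>0$ let
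$$
E_J=\{\,r_j\ge\delta L\ \text{ for }j\in J,\quad r_j\le1/\delta\ \text{ for }j\notin J\,\}.
$$
These sets are disjoint for large $L$. The bound shows that the upper limit as $L\to\infty$ of the mass of $\Phi_t$ outside $\bigcup_JE_J$ tends to zero with $\delta$. So it suffices to find the limit on each $E_J$ and then let $\delta\to0$.

*Step 3: the limit.* Renumber so that $J=\{0,\dots,k\}$, and let $D$ be the stratum $u_0=\dots=u_k=0$. Coordinates on $E_J$ are given by $x_1,\dots,x_k$, the angles $\alpha_1,\dots,\alpha_k$, and a point in a compact subset of $D$ that avoids the deeper strata. The function $x_0$ converges to $1-x_1-\dots-x_k$.

On $E_J$ we have $|u_j|\le e^{-\delta L}$ for $j\le k$. Hence, in these coordinates, every smooth form converges uniformly to its restriction to $D$. Also
$$
p_i^*f(\ell_a)=L\sum_{j\le k,\ p_i(j)=a}x_j+O(1),
$$
where the error is bounded in $C^1$. It follows that
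$$
p_i^*d\rho_a\ \longrightarrow\sum_{j\le k,\ p_i(j)=a}dx_j.
$$
Finally, by (4.2), $p_i^*\theta_a$ converges to the same sum of the $d\alpha_j$, plus a form pulled back from $D$. Here $d\alpha_0+\dots+d\alpha_k$ is itself pulled back from $D$.

A term that survives in the limit must contain $d\alpha_1\cdots d\alpha_k$. These factors can now come only from the $\theta_a$. So the term uses $k$ factors $\theta_a$ as well as $k$ factors $d\rho_a$. This forces it to use exactly $w_i$ symbols from each $\phi_i$, all indexed by the set $p_i(J)$. The parts of the $\theta_a$ pulled back from $D$ make no contribution. What remains is exactly the product in Definition 4.1, with $\vartheta_j=d\alpha_j$ and $\varrho_j=dx_j$.

The form $d\alpha_j\wedge dx_j$ is positive for the complex orientation. The torus has volume 1, and as $\delta\to0$ the range of $x$ fills out a simplex of volume $1/k!$. Summing over $J$ and over the charts gives (4.1). ∎

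## 5. The degeneration formula

To apply Proposition 4.2 we must extend the Gromov–Witten class over a model. Logarithmic stable maps provide such an extension.

Let $\mathcal M$ be the moduli space of genus $g$ stable logarithmic maps to $\mathcal Z/B$ of a fixed degree, with $n$ marked points of contact order zero. It is proper over $B$ and carries a virtual class, and away from $0$ it is the usual space of stable maps ([GS], [AC]). Evaluation is a logarithmic morphism from $\mathcal M$ to the fiber power of $\mathcal Z$.

The standard model $\mathcal W$ is a logarithmic modification of that fiber power. Pulling it back gives a modification $\mathcal M^\dagger$ of $\mathcal M$, with an induced virtual class [AW] and a proper map
$$
{\rm ev}:\mathcal M^\dagger\to\mathcal W.
$$
Over a disk this space decomposes according to the class $A\in H_2(Z_0;\mathbb Z)$ of the map. For a stratum $i_D:D\hookrightarrow\mathcal W$ define
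$$
[\mathcal M_{D,A}]^{\rm vir}=i_D^!\,[\mathcal M^\dagger_A]^{\rm vir}.
$$
This class is supported on logarithmic maps to the singular fiber $Z_0$. A stratum of depth $k$ corresponds to a $k$-simplex of positions of the marked points in the dual complex of $Z_0$.

For $A\in H_2(Z_0;\mathbb Z)$, write ${\rm GW}_A$ for the sum of the invariants (1.1) over the classes that map to $A$. By Lemma 2.1b, the classes that contribute agree modulo torsion.

**Theorem 5.1.** *Let $Z$ be the smooth fiber of a projective semistable degeneration, and let $\beta_i\in P_{w_i}$ for $i=1,\dots,n$. If $\sum w_i$ is odd, then ${\rm GW}_A(e^{c_1N}\beta_1,\dots,e^{c_nN}\beta_n)=0$. If $\sum w_i=2k$, then*
$$
{\rm GW}_A\big(e^{c_1N}\beta_1,\dots,e^{c_nN}\beta_n\big)=\frac1{k!}\sum_{{\rm depth}\,D=k}\ \int_{[\mathcal M_{D,A}]^{\rm vir}}{\rm ev}^*Q_D(c)\ \kappa, \tag{5.1}
$$
*where $Q_D$ is formed from any closed sections of $\mathcal C_{w_i}$ representing the $\beta_i$. The coefficients of these polynomials give the invariants ${\rm GW}_A$ for all constraints in $H^*(Z)$.*

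*Proof.* The coefficient of $\prod c_i^{j_i}/j_i!$ on the left is ${\rm GW}_A(N^{j_1}\beta_1,\dots,N^{j_n}\beta_n)$. By Lemma 2.1a it vanishes unless $\sum w_i=2\sum j_i$. This proves the first statement, and shows that the left side of (5.1) is homogeneous of degree $k$.

Representatives of the $\beta_i$ exist by Lemma 3.1. Let $\xi$ be the Poincaré dual, on the manifold $\mathcal W$ over a disk, of ${\rm ev}_*(\kappa\cap[\mathcal M_A^\dagger]^{\rm vir})$. Its restriction to $Z^n$ is the class defining ${\rm GW}_A$. Gysin pullback commutes with proper pushforward, so $\xi|_D$ is dual to ${\rm ev}_*(\kappa\cap[\mathcal M_{D,A}]^{\rm vir})$. Now (5.1) follows from Proposition 4.2. The last statement follows from (2.1). ∎

Since $\kappa$ is arbitrary, (5.1) is an identity between classes in $H_*(\overline{\mathcal M}_{g,n})$. For $k=0$ it is the familiar decomposition, in which the marked points are distributed among the components of $Z_0$. The simplest new case is the following.

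**Corollary 5.2.** *Let $\beta,\beta'\in P_w$ have residues $b_J,b'_J$ as in (3.2), and let $\gamma_3,\dots,\gamma_n\in P_0$. Then*
$$
{\rm GW}_A(\beta,N^w\beta',\gamma_3,\dots,\gamma_n)=\epsilon\sum_D\int_{[\mathcal M_{D,A}]^{\rm vir}}{\rm ev}_1^*b_J\ {\rm ev}_2^*b'_{J'}\Big(\prod_{i\ge3}{\rm ev}_i^*\gamma_i\Big)\kappa.
$$
*The sum is over the strata of depth $w$ for which $p_1$ and $p_2$ are injective on $\{0,\dots,w\}$, the sets $J$ and $J'$ are their images, and $\epsilon=(-1)^{w\deg b_J+w(w-1)/2}$.*

*Proof.* Take the coefficient of $c_2^w$ in (5.1). On the other strata one of the two residues vanishes. In the standard model the components defining $D$ can be ordered so that every $p_i$ preserves order. The relevant term of $Q_D$ is then $\langle\vartheta_1\cdots\vartheta_w\,b_J\,\varrho_1\cdots\varrho_w\,b'_{J'}\rangle$, which gives the stated sign. ∎

## 6. The sum formula

Now suppose that $Z_0=X\cup_VY$. In this case we can evaluate both the residue polynomials and the contributions of the strata.

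Here $N^2=0$, so $H^*(Z)=P_0\oplus P_1\oplus NP_1$. The weight spectral sequence [PS, Ch. 11] describes these spaces in terms of the inclusions $i_X$ and $i_Y$ of $V$:
$$
P_0\cong\frac{\{(\gamma_X,\gamma_Y):i_X^*\gamma_X=i_Y^*\gamma_Y\}}{\{(i_{X*}v,-i_{Y*}v):v\in H^*(V)\}},\qquad P_1\cong\ker i_{X*}\cap\ker i_{Y*}. \tag{6.1}
$$
The first map lifts a class to $H^*(Z_0)$ and restricts it to $X$ and $Y$. The second takes $\beta$ to the class $b\in H^*(V)$ with ${\rm Res}\,\beta=\theta_Y\otimes b$. In other words, $b$ is the integral of $\beta$ over the circles in the neck.

We next recall the relative invariants. Let $\widetilde{\mathcal M}$ be the union of the Deligne–Mumford spaces of possibly disconnected pointed curves, with a point assigned to each unstable type. We regard ${\rm GT}_Z(\gamma_1,\dots,\gamma_n)$ as a class in $H_*(\widetilde{\mathcal M})$ for each curve class in $H_2(Z_0;\mathbb Z)$. Any constraint may carry a power of $\psi$, which we omit from the notation.

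For each vector $s=(s_1,\dots,s_\ell)$ of contact orders, the relative invariant ${\rm GT}^V_X$ takes values in $H_*(\widetilde{\mathcal M}\times V^\ell)$. The convolution $*$ intersects with the diagonal of $V^\ell\times V^\ell$ and glues the domains. It then adds the curve classes and sums over $s$ with coefficient $s_1\cdots s_\ell/\ell!$.

Let $\mathbb P_V$ be the projective completion of the normal bundle of $V$ in $X$, with sections $V_0$ and $V_\infty$. For classes $v_1,\dots,v_r$ on $V$, with $r\ge1$, let $R(v_1,\dots,v_r)$ be the *rubber invariant*. It counts possibly disconnected maps to $\mathbb P_V$, relative to both sections, modulo the $\mathbb C^*$ action. By the rigidification lemma of [MP], it is an ordinary relative invariant:
$$
R(v_1,\dots,v_r)={\rm GT}^{V_0\cup V_\infty}_{\mathbb P_V}\big([V_0]\,v_1,\ v_2,\dots,v_r\big). \tag{6.2}
$$

The standard model $\mathcal W$ is now the space of $n$ points on the expansions of $\mathcal Z$ [AF]. Its strata of depth $k$ correspond to ordered partitions
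$$
\{1,\dots,n\}=S_0\sqcup S_1\sqcup\dots\sqcup S_{k+1}\qquad\text{with }S_1,\dots,S_k\ne\emptyset. \tag{6.3}
$$
A general point of such a stratum is a chain $X\cup\mathbb P_V\cup\dots\cup\mathbb P_V\cup Y$. The points in $S_0$ lie on $X$, those in $S_{k+1}$ lie on $Y$, and those in $S_l$ lie on the $l$th copy of $\mathbb P_V$, which we call *level* $l$.

Jun Li's space of stable maps to expansions has an evaluation map to $\mathcal W$, which contracts the unmarked levels. Pushing forward its virtual class, capped with $\kappa$, gives a class $\xi$ on $\mathcal W$ that extends ${\rm GT}_Z$. Its restrictions to the strata are known.

**Proposition 6.1** ([Li2], [K]). *Let $D$ be the stratum (6.3). Let $\eta_i$ be a class on $X$, $V$ or $Y$, according to the position of the $i$th point, and let $\eta_S$ denote the list of the $\eta_i$ with $i\in S$. Then $\int_D(\prod p_i^*\eta_i)\,\xi$, with the factors ordered as in (6.3), is the pairing of $\kappa$ with*
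$$
{\rm GT}^V_X(\eta_{S_0})*R(\eta_{S_1})*\dots*R(\eta_{S_k})*{\rm GT}^V_Y(\eta_{S_{k+1}}).
$$

Indeed, $D$ is the intersection of $k+1$ divisors. Each pulls back to the divisor where a singular locus of the expanded target separates $S_0\cup\dots\cup S_l$ from the other marked points. Intersecting with the first gives the cycle form of the degeneration formula of [Li2]. Each further intersection splits one rubber factor off the relative moduli space of $(Y,V)$, with the same gluing coefficient; see [K], and also [GV, §3] and [ABPZ, §3].

**Theorem 6.2** (Sum formula). *Let $Z$ be the smooth fiber of a projective degeneration to $X\cup_VY$. An invariant with constraints from $P_0$, $P_1$ and $NP_1$ vanishes unless it has equally many from $P_1$ and from $NP_1$.*

*Let $\beta_1,\dots,\beta_k,\beta'_1,\dots,\beta'_k\in P_1$ have residues $b_i,b'_i$, and let $\gamma_1,\dots,\gamma_r\in P_0$ be lifted in any way to $H^*(Z_0)$. Then*
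$$
\begin{aligned}
&{\rm GT}_Z(\beta_1,N\beta'_1,\dots,\beta_k,N\beta'_k,\gamma_1,\dots,\gamma_r)\\
&\quad=\frac{(-1)^{\sum\deg b_i}}{k!}\sum\pm\ {\rm GT}^V_X(\gamma_{S_0})*R_1*\dots*R_k*{\rm GT}^V_Y(\gamma_{S_{k+1}}),
\end{aligned} \tag{6.4}
$$
*where $R_l=R(b_{\sigma(l)},b'_{\sigma'(l)},\gamma_{S_l})$. The sum is over all permutations $\sigma,\sigma'$ of $\{1,\dots,k\}$ and all partitions of $\{1,\dots,r\}$ into possibly empty sets $S_0,\dots,S_{k+1}$. The sign $\pm$ is the sign of reordering the constraints as classes on $Z$.*

*Proof.* The proof of Lemma 2.1a applies equally to disconnected domains, and gives the first statement. The left side of (6.4) is the coefficient of $c_1'\cdots c_k'$ in the invariant with constraints $e^{c_iN}\beta_i$, $e^{c_i'N}\beta_i'$ and $\gamma_j$. We apply Proposition 4.2 to the class $\xi$ above.

Let $D$ be a stratum of depth $k$. If one of the $2k$ constraints from $P_1$ lies on $X$ or $Y$, its residue is zero. If it lies on level $l$, then (1.2) takes $\theta_Y$ to an element $\vartheta'_l$ that depends only on $l$. This element is a sum of $l$ of the $\vartheta_j$, and the sets of summands increase with $l$. So $\vartheta'_1,\dots,\vartheta'_k$ is an integral basis of $M_D$, and we may compute $\langle\,\cdot\,\rangle$ in this basis.

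It follows that $Q_D=0$ unless each level carries exactly two constraints from $P_1$. Two adjacent constraints on level $l$, with residues $b,b'$ and parameters $c,c'$, contribute
$$
(\vartheta_l'+c\varrho_l')\,b\ (\vartheta_l'+c'\varrho_l')\,b'=(-1)^{\deg b}\,(c'-c)\ \vartheta_l'\varrho_l'\ b\,b'.
$$
Thus $Q_D$ is a product of $k$ linear factors, one for each level, times the product of the residues and the $\gamma_j$.

The monomial $c'_1\cdots c'_k$ occurs in this product exactly when each level carries one $\beta_i$ and one $\beta'_j$. Those strata are indexed by $\sigma$, $\sigma'$ and the partition of the $\gamma_j$. Evaluating each by Proposition 6.1 gives (6.4). ∎

To pass to generating functions, give the constraints formal coefficients of matching parity, divide (6.4) by $k!\,k!\,r!$ and sum. The sum over $\sigma$ and $\sigma'$ cancels $k!\,k!$, and the remaining $1/k!$ produces the exponential in (0.2).

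In the next two statements, the *theory* of a manifold means its descendant invariants in all genera, with arbitrary constraints and with curve classes taken modulo torsion.

**Corollary 6.3** (Mayer–Vietoris). *Under the identifications (6.1), the theory of $Z$ is effectively determined by the theories of $X$, $Y$ and $V$ and the restriction maps from $H^*(X)$ and $H^*(Y)$ to $H^*(V)$.*

*Proof.* By Theorems 1 and 2 of [MP], the relative invariants of $\mathbb P_V$ are effectively determined by the theory of $V$ and the Chern class of the normal bundle, and those of $(X,V)$ by the theories of $X$ and $V$ and the restriction map. The same holds for $(Y,V)$. Now apply (6.2), Theorem 6.2 and Lemma 2.1b. ∎

**Corollary 6.4.** *Let $U\subset\mathbb P^m$ be a projective manifold. The theory of any smooth complete intersection $Z$ of $U$ with hypersurfaces, together with the map $H^*(U)\to H^*(Z)$, is effectively determined by the same data for $U$ and its smooth linear sections.*

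*Proof.* We use the degeneration of [MP] and [ABPZ], and induct on the dimension and then on the degrees. Suppose that $Z$ has degrees $(\mathbf d,e)$ with $e>1$. Let $X$, $Y'$, $V$ and $C$ be general complete intersections in $U$ of degrees
$$
(\mathbf d,e-1),\qquad(\mathbf d,1),\qquad(\mathbf d,e-1,1),\qquad(\mathbf d,e-1,1,e).
$$
Factoring the last equation degenerates $Z$ to $X\cup_VY$, where $Y$ is the blowup of $Y'$ along $C$. The data of $X$, $Y'$, $V$ and $C$ are known by induction.

By the Lefschetz theorems, the cohomology of each of these is the sum of the image of $H^*(U)$ and its orthogonal complement. The complement restricts to zero on any further hypersurface section. Hence all restriction and Gysin maps among them are known.

The theory of a blowup is determined by those of the manifold and the center, the restriction map, and the Chern classes of the normal bundle [F, Theorem B]. So the theory of $Y$ is known, as is the map $H^*(Y)\to H^*(V)$, and Corollary 6.3 gives the theory of $Z$. Classes from $U$ lie in $P_0$ and have evident lifts, which gives the map from $H^*(U)$. ∎

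For $U=\mathbb P^m$ this is the main theorem of [ABPZ]. The proof above needs no knowledge of the monodromy group.

## 7. Examples

We conclude with three examples. The first checks the signs and coefficients of Theorem 6.2 against a known number, the second treats curves, and the third shows that projectivity cannot be dropped.

**Example 7.1.** *Lines on the quartic threefold.*

Degenerate the quartic $Z$ to $X\cup_VY$, where $X$ is a cubic threefold, $V$ is a cubic surface with hyperplane class $h$, and $Y$ is the blowup of $\mathbb P^3$ along a curve $C\subset V$ of class $4h$. By (6.1), $P_1$ is the six-dimensional space of classes $b\in H^2(V)$ with $b\cdot h=0$. In degree zero Theorem 6.2 gives $\int_Z\beta\cup N\beta'=b\cdot b'$. We compute the genus zero invariant $\langle\beta,N\beta'\rangle$ in the class of a line.

Suppose first that the rubber curve lies in the fibers of $\mathbb P_V$. Each of its components has at least two contact points, and there are two further marked points. Its moduli space then has positive-dimensional fibers on which all evaluation maps are constant, so it contributes zero.

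Otherwise the rubber curve lies over one of the 27 lines $\Lambda\subset V$. Then the curve in $X$ is empty, and there is a single contact with $Y$, where an exceptional fiber over $C$ is attached. This imposes the constraint $4h$. The rubber moduli space is $\overline{\mathcal M}_{0,3}(V,\Lambda)$, so
$$
\langle\beta,N\beta'\rangle=\sum_\Lambda(b\cdot\Lambda)(b'\cdot\Lambda)(4h\cdot\Lambda).
$$
By invariance under the Weyl group, $\sum(b\cdot\Lambda)(b'\cdot\Lambda)$ is a multiple of $b\cdot b'$. A root has square $-2$, pairs to $\pm1$ with twelve lines and to zero with the rest, so the multiple is $-6$. Therefore
$$
\langle\beta,N\beta'\rangle=-24\int_Z\beta\cup N\beta'.
$$
This is the known eigenvalue $-4!$ of quantum multiplication by the hyperplane class on $H^3$ of the quartic.

**Example 7.2.** *Odd classes on curves.*

Any curve of positive genus can be degenerated so that $X$ and $Y$ are disjoint unions of spheres and $V$ is finite. Then $P_1$ is the space of cycles in the dual graph, and $H^1(Z)=P_1\oplus NP_1$. Connected rubber classes over a point are double ramification cycles. So (6.4) writes every Gromov–Witten class of $Z$ with odd constraints as an explicit sum of relative classes of spheres, glued to one another through $k$ levels of double ramification cycles. In [OP] and [J] the odd constraints are instead removed recursively.

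**Example 7.3.** *Corollary 6.3 fails for general symplectic sums.*

Let $F$ be a surface of genus at least 3. Let $X$ and $Y$ be copies of $F\times S^2$, and let $V$ be two fibers $F$. Form the symplectic sum using the identity on one fiber and, on the other, an area-preserving map $\varphi$ that acts trivially on $H=H_1(F)$. The sum is $Z_\varphi=M_\varphi\times S^1$, where $M_\varphi$ is the mapping torus. The theories of $X$, $Y$ and $V$ and the restriction maps do not depend on $\varphi$.

The fourfold cup product on $H^1(Z_\varphi)$ is
$$
e_1\wedge(e_2\wedge\omega+\tau).
$$
Here $e_1$ and $e_2$ are the classes of the two circles, $\omega\in\Lambda^2H$ is the intersection form, and $\tau\in\Lambda^3H$ represents the Johnson homomorphism of $\varphi$ [Jo]. This element is divisible by two independent vectors exactly when $\tau\in\omega\wedge H$. That holds for $\varphi={\rm id}$. It fails for suitable $\varphi$, because the Johnson homomorphism maps onto $\Lambda^3H/(\omega\wedge H)$. Thus even the degree zero invariants of $Z_\varphi$ depend on $\varphi$, and a formula for all symplectic sums must use more than the cohomological data of the gluing.
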